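\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tw}{\tilde{w}}
\newcommand{\dn}[1]{{y{\downarrow}#1}}
\newcommand{\Rm}{R_{\max}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\free}{free}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\obj}{obj}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\poly}{poly}

\title{Faster Approximate and Exact Weighted $b$--Matching\\ in Dense Nonbipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two randomized algorithms for maximum weight uncapacitated $b$--matching in nonbipartite graphs. Let $B$ be the sum of the vertex capacities. The first algorithm finds a $(1-\delta)$ approximation in $\tO(B^2/\sqrt{\delta})$ time, and the second finds an optimum solution in $\tO(B^{7/3})$ time. The dependence on the largest weight is polylogarithmic. For ordinary weighted matching $B=n$, and the earlier bounds on dense graphs were $\tO(n^2/\delta)$ and $\tO(n^{2.5})$, the latter dating from 1991. The algorithms rest on two ideas. A random perturbation of the weights leaves only $\tO(n)$ edges nearly tight for every feasible dual solution, so that Edmonds' algorithm can inspect edges lazily. In addition, most edges of a dense graph either tolerate a large error in their weight, or lie in one of a few pieces on which the dual can be moved rigidly.
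\end{abstract}

\section{Introduction}
This paper studies how the cost of weighted matching in nonbipartite graphs grows with the required accuracy.

\begin{definition}
In the {\bf $b$--matching} problem we are given a simple graph $G=(V,E)$ with $n$ vertices and $m$ edges, integer weights $w_e\in[1,W]$ and integer capacities $b_i\ge1$. We seek integer multiplicities $x_e\ge0$ that maximize $\sum_e w_ex_e$, subject to $\sum_{e\ni i}x_e\le b_i$ for all $i$. Let $B=\sum_i b_i$. Ordinary matching is the case $b_i=1$. The notation $\tO(\cdot)$ hides powers of $\log(BW)$.
\end{definition}

Ahn and Guha \cite{AG} gave the first near linear time approximation scheme for this problem and for its capacitated version. It takes $O(m\poly(\delta^{-1},\log n))$ time and makes $\tO(\delta^{-4})$ passes over the edges. For ordinary matching, Duan and Pettie \cite{DP} need only $\tO(m/\delta)$ time. Huang and Pettie \cite{HP} extended that bound to $b$--matching in explicitly listed multigraphs. Exact weighted matching takes $\tO(m\sqrt n)$ time by Gabow and Tarjan \cite{GT}; Duan, Pettie and Su \cite{DPS} improved the logarithmic factors. For general capacities Gabow \cite{Gabow} gives $\tO(nm)$.

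Much faster algorithms are known in two special cases. The bipartite problem is a minimum cost flow problem, solvable in $\tO(m+n^{1.5})$ or $m^{1+o(1)}$ time \cite{BLL,CKL}; see \cite{HJS} for a combinatorial algorithm on dense graphs. For unweighted nonbipartite matching, recent preprints give $m^{1+o(1)}$ time \cite{OpenAI} and $n^{2+o(1)}$ time \cite{LLZ}. The known ways of adding weights cost a factor $W$, whether by reduction to the unweighted case \cite{HK,Pettie} or by matrix multiplication \cite{CGS}. Thus, to our knowledge, the best bound for a dense nonbipartite graph with polynomially bounded weights has remained $\tO(n^2\min\{1/\delta,\sqrt n\})$, even when all $b_i=1$.

\subsection{Existing Approaches and Challenges}
The scaling algorithms move the dual variables in small steps and look at every edge in every step. After $D$ steps of a scale about $n/D$ vertices are still unsettled, and each of these can be settled by one more search of the graph. This gives the factors $1/\delta$ and $\sqrt n$.

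To improve on them, most edges have to be skipped in most steps. The combinatorial flow algorithms for dense graphs \cite{BBST,BBLST} do this by giving each edge a length, which determines how often it is examined. They use expanders to show that some good flow is short. Two difficulties arise in our setting. First, a flow in the bipartite relaxation may violate the odd-set constraints, so it does not certify that alternating paths can be rerouted. Second, rerouting changes the weight, and a scaling algorithm needs a dual solution that is feasible on {\em all} edges, including the skipped ones.

\subsection{Contributions}
\paragraph{Main Results.}
All algorithms below are randomized and succeed with high probability.

\begin{theorem}[{\sc Approximate $b$--matching}]\label{thm:approx}
For any graph and any $\delta\in(0,1)$, we can find an integral $(1-\delta)$-approximate maximum weight $b$--matching in $\tO(B^2/\sqrt\delta)$ time.
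\end{theorem}

\begin{theorem}[{\sc Exact $b$--matching}]\label{thm:exact}
For any graph, we can find a maximum weight $b$--matching in $\tO(B^{7/3})$ time. In particular, a maximum weight matching can be found in $\tO(n^{7/3})$ time.
\end{theorem}

Suppose that the capacities are at most polylogarithmic, so that $B=\tO(n)$. Then Theorem~\ref{thm:approx} improves on $\tO(m/\delta)$ when $m\gg n^2\sqrt\delta$, and Theorem~\ref{thm:exact} improves on $\tO(m\sqrt n)$ when $m\gg n^{11/6}$. Neither theorem uses \cite{OpenAI,LLZ} or fast matrix multiplication.

Replacing each vertex $i$ by $b_i$ copies reduces $b$--matching to matching in a simple graph with $B$ vertices. It therefore suffices to treat ordinary matching. Both theorems follow from the next one.

\begin{theorem}[{\sc Matching all but a few vertices}]\label{thm:core}
Given a weighted graph $G$ with $n$ vertices and $1\le D\le n^{2/3}$, in $\tO(n^2\sqrt D)$ time we can find a set $X$ of $\tO(n/D)$ vertices and a maximum weight matching of $G-X$. In $\tO(n^3/D)$ further time we can find a maximum weight matching of $G$.
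\end{theorem}

Theorem~\ref{thm:exact} is the case $D=n^{2/3}$.

The bound one would most like is $m^{1+o(1)}$ for the exact problem, or at least $\tO(n^2)$, with arbitrary vertex and edge capacities. We do not prove this. Our algorithms do not handle edge capacities, they are not streaming algorithms, and the earlier bounds remain better for sparse graphs and for large $B$.

\paragraph{Technical Themes.}
{\em Perturbation.} We perturb each weight by a geometric random variable, scaled by a tolerance $t_e$. Every feasible dual then has only $\tO(n)$ nearly tight edges. Edmonds' algorithm can run on those edges alone and inspect $e$ only once per $t_e$ units of time.

{\em Prices and hubs.} To decide which edges can have a large tolerance, we offer a bonus on a random sample of the edges and solve small matching problems. If little of the sample is ever used, we obtain a dual solution that leaves a constant fraction of the edges slack. Otherwise the edges that were used contain expanders, along which an optimum dual moves almost rigidly. We replace such a piece by a complete bipartite graph, which we call a hub. The certificates are true matchings, so odd sets cause no loss. Classifying the edges costs $\tO(\sqrt D)$ scans of the graph. After that, $D$ dual steps also cost only $\tO(\sqrt D)$ scans.

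Several ingredients are borrowed. Ignoring large odd sets is central to \cite{AG}. Dissolving large blossoms into vertex duals, and postponing a few free vertices with dummy vertices, come from \cite{DPS}. The doubling of sampling weights is Clarkson's method \cite{Clarkson}; Assadi \cite{Assadi} applied it to matching with a union bound over laminar duals. Our tolerances and hubs are analogues of the edge lengths and shortcuts of \cite{BBST,BBLST}. The perturbation is in the spirit of exponential shifts \cite{MPX} and of entropy regularization \cite{CST}.

\paragraph{Roadmap.}
Section~\ref{sec:lazy} develops the lazy version of Edmonds' algorithm. Section~\ref{sec:step} uses it to improve a dual solution, assuming a classification of the edges that is constructed in Section~\ref{sec:classify}. Sections~\ref{sec:scale} and \ref{sec:approx} prove Theorems~\ref{thm:core} and \ref{thm:approx}.

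\section{Perturbations to Speed Up Edmonds' Algorithm}\label{sec:lazy}
In Sections~\ref{sec:lazy}--\ref{sec:scale}, $n$ is a power of two and the graph is padded with isolated vertices. Weights are integers of either sign. All numbers that occur have absolute value $(nW)^{O(1)}$. Let $L=\Theta(\log (nW))$ be a power of two with $L\ge C\log(nW)$, where $C$ is a sufficiently large constant. We may assume $L\le n^{1/10}$, since otherwise a cubic algorithm takes $\tO(1)$ time. Each random event that we rely on holds with probability at least $1-n^{-c}$ for a large constant $c$, and we assume that all of them hold.

\subsection{Potentials and Existing Tools}
\begin{definition}[{\sc Potentials}]
A {\bf potential} is a vector $y\ge0$ indexed by $V$. Put $w^y_{ij}=w_{ij}-y_i-y_j$. For a matching $M$ with set of unmatched vertices $\free(M)$, define
\[
\val^w_y(M)=w(M)+y(\free(M))=y(V)+w^y(M),\qquad f_w(y)=\max_M\val^w_y(M).
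\]
The {\bf clusters} of $y$ are the components of $(V,\{e:w^y_e>0\})$. We call $y$ {\bf $\tau$-clustered} if each cluster has at most $\tau$ vertices. Let $\dn R$ be the potential with entries $\max\{y_i-R,0\}$.
\end{definition}

We omit $w$ from the notation when it is the current weight function. The function $f_w(y)$ is jointly convex in $(w,y)$ and nondecreasing in every coordinate. The optimum is $\nu=f(0)$. Raising every $y_i$ by at most $c$, or every $w_e$ by at most $2c$, raises $f$ by at most $nc$. Our aim is a clustered potential with $f(y)$ close to $\nu$.

A {\bf dual} $\pi=(p,z)$ consists of a half-integral potential $p$ and integers $z_K\ge0$ on a laminar family of odd sets $K$. Define
\[
\cov_\pi(i,j)=p_i+p_j+\sum_{K\ni i,j}z_K,\qquad \obj(\pi)=p(V)+\sum_Kz_K\frac{|K|-1}2 .
\]
The {\bf slack} of $e$ is $\cov_\pi(e)-w_e$, and $\pi$ is feasible if no slack is negative. Since the entries are bounded by $(nW)^{O(1)}$, {\em there are at most $2^{nL}$ duals}. For every matching $M$ and every $a\le p$,
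\begin{equation}\label{eq:weak}
\sum_{e\in M}\cov_\pi(e)+a(\free(M))\le\obj(\pi).
\end{equation}

We use Edmonds' algorithm \cite{Edmonds} in the implementation of Galil, Micali and Gabow \cite{GMG}. A {\bf state} consists of a matching $M$, a nested family of blossoms, and a feasible dual with $z$ supported on the blossoms, such that matched edges and the edges of blossom cycles have slack zero. A state satisfies $\obj(\pi)=\val_p(M)$. The following facts are standard.
\begin{enumerate}[(E1)]
\item A {\em search} grows alternating trees from a set of free vertices, the roots, along edges of slack zero. It changes the dual continuously and maintains a state. Per unit of time, $p$ falls by $1$ at each root, each $p_i$ changes by at most $1$, and each slack changes by at most $2$. The value $z_K$ increases only on maximal blossoms, at rate $2$.
\item A search runs until an augmentation or until a prescribed time, at cost $O((n+m)\log n)$. If the roots have equal values of $p$ modulo $1$, then $p$ stays half-integral and $z$ stays integral.
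\item One search from a single root with $p_i>0$ decreases the number of free vertices with $p_i>0$. When there are none, the matching has maximum weight.
\end{enumerate}
Hence an optimum state of a graph on $s$ vertices can be found in $\tO(s^3)$ time, and $f(y)$ can be evaluated in $\tO(n^2+n\tau^2)$ time if $y$ is $\tau$-clustered.

\subsection{A Lazy Implementation}
To {\bf perturb} an edge $e$ with {\bf tolerance} $t_e$ is to replace its weight by $\tw_e=w_e-t_e(L-J_e)$. Here the $J_e$ are independent, with $\Pr[J_e\ge j]=2^{-j}$ for $j=0,1,\dots$. Tolerances are always integral powers of two.

\begin{lemma}\label{lem:perturb}
Perturb a fixed set $A$ of $\tO(n^2)$ edges. With high probability $w_e-Lt_e\le\tw_e\le w_e$ on $A$, and every dual that is feasible for $\tw$ on $A$ has at most $64nL$ edges $e\in A$ of slack at most $4t_e$.
\end{lemma}
\begin{proof}
The first claim says that all $J_e\le L$. For the second, fix a dual. Let $j_e\ge0$ be the least value of $J_e$ that makes the slack of $e$ negative. The slack is negative with probability $2^{-j_e}$. It lies in $[0,4t_e]$ only if $j_e-5\le J_e<j_e$, which has probability at most $32\cdot2^{-j_e}$. Let $Y_e=0$ in the first case, $Y_e=33/32$ if the slack lies in $[0,4t_e]$, and $Y_e=1$ otherwise. Then $\mathbb E\prod_eY_e\le1$. So the dual is feasible with more than $64nL$ such edges with probability at most $(33/32)^{-64nL}\le2^{-2nL}$. A union bound over the duals finishes the proof.
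\end{proof}

\begin{lemma}[{\sc Lazy solver}]\label{lem:lazy}
Consider a multigraph with weights $\tw$ and tolerances $t_e\ge u$, where $u$ is a power of two. Suppose that its edge set is a union of $O(1)$ sets for which the conclusion of Lemma~\ref{lem:perturb} holds. Let $a$ be an integer potential (the {\bf floor}) and $R$ a positive integer (the {\bf horizon}). Suppose that the edges with $\tw^a_e>2R$ form components with at most $\tau$ vertices. After $\tO(n\tau^2)$ preprocessing, which depends only on $a$, $R$ and these edges, in time
\[
\tO\Big(n^2+\frac{nR}u+\sum_e\frac{\min\{2R,(\tw^a_e)^+\}}{t_e}\Big)
\]
we can find
\begin{enumerate}[(i)]
\item a state $(M,\pi)$ with $p\ge a$ and with $p=a$ on $\free(M)$, so that $\obj(\pi)=\val^{\tw}_a(M)=f_{\tw}(a)$;
\item an integer potential $y'\ge a$, $\tau$-clustered for $\tw$, with $f_{\tw}(y')\le f_{\tw}(a)+nR/\tau+n$.
\end{enumerate}
\end{lemma}
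\begin{proof}
In the preprocessing we find an optimum state for the weights $\tw^a_e-2R$ on each of the components. Adding $a_i+R$ to each $p_i$ gives a state for $\tw$ on the whole graph. In it $p_i\ge a_i+R$, with equality at free vertices, and no blossom has more than $\tau$ vertices. We now search from all free vertices for a total time $R$, restarting after each augmentation. At time $s$ we have $p_i\ge a_i+R-s$, with equality at free vertices. At time $R$ this gives (i).

For an edge $e$, divide time into windows of length $t_e$. Before time $R-\tw^a_e/2$ the slack of $e$ is positive, so we ignore the windows that end earlier. At the start of any other window we {\em inspect} $e$, and make it {\em active} for this window if its slack is at most $2t_e$. By (E1), an inactive edge has positive slack throughout the window. It therefore suffices to search among the active edges, restarting at each multiple of $u$. Also by (E1), an active edge has slack at most $4t_e$, so $O(nL)$ edges are active at any time.

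There are $O(n+R/u)$ searches, each of cost $\tO(n)$. After $\tO(n)$ work at each multiple of $u$, an inspection is a lowest common ancestor query in the blossom forest. The sum in the time bound counts the inspections, apart from $O(1)$ per edge.

For (ii), call a blossom {\em large} if it has more than $\tau$ vertices. At any time at most $n/\tau$ maximal blossoms are large, so at the end $\sum_{K\text{ large}}z_K\le2nR/\tau$. Let $y'_i$ be $p_i+\frac12\sum_{K\ni i\text{ large}}z_K$, rounded up. Together with $z$ on the other blossoms, $y'$ is a feasible dual. So $y'$ is $\tau$-clustered. The objective has grown by at most $\frac12\sum_{K\text{ large}}z_K+n$, and \eqref{eq:weak} gives the bound.
\end{proof}

\section{Prices, Hubs, and a Descent Step}\label{sec:step}
In this section and the next the graph is simple, $D$ is a power of four with $2L\le D\le n^{2/3}$, and $\Gamma\ge nL^3$ is a power of two. Set
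\begin{equation}\label{eq:param}
\tau=DL^2,\qquad g=\frac\Gamma{L^2},\qquad u=\frac g{nL},\qquad r=u\sqrt D,\qquad \Rm=\frac{D\Gamma}n=DL^3u .
\end{equation}
Here $g$ is the unit of error and $u$ is the smallest tolerance. Note that $n\Rm/\tau=nLu=g\ge n$, and that $n\tau^2$ and $n\tau\Rm/u$ are both $\tO(nD^2)\le\tO(n^2\sqrt D)$.

We are given an integer $\tau$-clustered potential $y$ with $f(y)\le\nu+\Gamma$, and a power of two $R$ with $2Lu\le R\le\Rm$. An edge is {\bf internal} if its ends lie in the same cluster of $y$, and {\bf external} otherwise. There are at most $n\tau$ internal edges, and $w^y_e\le0$ on external edges.

\begin{theorem}[{\sc Descent step}]\label{thm:step}
In $\tO(n^2\sqrt D)$ time we can find an integer $\tau$-clustered potential $\hat y$ with
\[
f(\hat y)\le f(\dn R)+\big[f(y)-f(\dn{\tfrac R2})\big]+O(g).
\]
\end{theorem}

The next lemma turns a potential into a clustered one.

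\begin{lemma}\label{lem:recluster}
Given an integer potential $a\ge\dn R$, we can find an integer $\tau$-clustered potential $\hat y\ge a$ with $f(\hat y)\le f(a)+3g$, in time $\tO\big(n^2\sqrt D+\sum_e\min\{2R,(w^a_e)^+\}/u\big)$.
\end{lemma}
\begin{proof}
Every edge with $w^a_e>2R$ is internal. Perturb all edges with tolerance $u$, and apply Lemma~\ref{lem:lazy}(ii) with floor $a$ and horizon $R$. Add $Lu$ to each entry of the result $y'$ to get $\hat y$. Then $w^{\hat y}\le\tw^{y'}$, so $\hat y$ is $\tau$-clustered and $f(\hat y)\le f_{\tw}(y')+nLu\le f(a)+3g$.
\end{proof}

If $R\le r$, then Lemma~\ref{lem:recluster} with $a=\dn R$ already proves Theorem~\ref{thm:step}. From now on let $R>r$. For the analysis only, fix a $\tau$-clustered potential $y^*$ with
\begin{equation}\label{eq:star}
y^*\ge\dn R,\qquad f(y^*)\le f(\dn R)+3g .
\end{equation}
It exists by Lemma~\ref{lem:recluster}, and we choose it before making any further random choice.

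\begin{theorem}[Proved in Section~\ref{sec:classify}]\label{thm:classify}
In $\tO(n^2\sqrt D)$ time we can partition the edges into {\bf plain}, {\bf priced} and {\bf covered} edges, with the following properties.
\begin{enumerate}[(a)]
\item There are $\tO(n^2/\sqrt D+n\tau)$ plain edges, and they include all internal edges.
\item Each priced edge has a price $\beta_e\in[L^3u,r]$ that is a power of two. The sum of $1/\beta_e$ over these edges is $\tO(n^2/r)$. With $\beta_e=0$ on the other edges, $f_{w+\beta}(\dn r)\le f(y)+2\Gamma$.
\item We find a family of {\bf hubs}. A hub $H$ is a pair of disjoint vertex sets $(H^+,H^-)$, and each vertex lies in at most $L$ hubs. Each covered edge joins the two sides of a hub. There exist numbers $\epsilon_H\ge0$ with $\sum_H\epsilon_H\le18R/L^2$ such that
\[
y^*_i+y^*_j\ge y_i+y_j-\epsilon_H\qquad\text{for all }i\in H^+,\ j\in H^-.
\]
\end{enumerate}
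\end{theorem}

\subsection{Completing the Hubs}
For each hub $H$ and each pair $(i,j)\in H^+\times H^-$, create a new {\bf virtual edge} of weight $y_i+y_j$. Let $w^h$ be the weight function of the multigraph with all real and virtual edges. Clearly $f_{w^h}(y)=f(y)$. We show that the virtual edges also matter little at $\dn R$.

\begin{lemma}\label{lem:hub}
$f_{w^h}(\dn R)\le f(\dn R)+\big[f(y)-f(\dn{\frac R2})\big]+75g$.
\end{lemma}
\begin{proof}
Put $a=\dn R$ and $a'=\dn{\frac R2}$. Let $M_0$ be a matching of real edges that attains $f(a')$. Call a vertex {\em special} if it is free in $M_0$ and $y_i>R/2$. If there are $k$ special vertices, then $f(y)\ge\val_y(M_0)\ge f(a')+kR/2$. Since $f(a')\ge\nu$, we get $k\le2\Gamma/R$.

Let $N$ attain $f_{w^h}(a)$. The components of $N\triangle M_0$ that contain a special vertex are at most $k$ paths, which we call special. Choose $N$ so that they contain as few virtual edges as possible.

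We claim that a special path has at most two virtual edges from any one hub. Otherwise it traverses two of them in the same direction, say $(i_1,j_1)$ and later $(i_2,j_2)$. Replace them in $N$ by the virtual edges $(i_1,j_2)$ and $(i_2,j_1)$. This changes neither the weight of $N$ nor its free vertices. The segment from $j_1$ to $i_2$ splits off as a cycle, and the path has fewer virtual edges. This contradicts the choice of $N$.

Let $N_1$ be obtained from $M_0$ by switching along the special paths, and $N_2$ by switching along the other components. All values below are taken with the weights $w^h$. We have
\[
\val_a(N)=\val_a(N_1)+\val_a(N_2)-\val_a(M_0).
\]
A vertex that is free in $M_0$ and matched in $N_2$ is not special, so $a_i=a'_i=0$ there. As $a\le a'\le y$, it follows that
\[
\val_a(N_2)-\val_a(M_0)\le\val_{a'}(N_2)-\val_{a'}(M_0)\le f(y)-f(a').
\]
The matching $N_1$ has at most $2k$ virtual edges from each hub $H$. By Theorem~\ref{thm:classify}(c), each of them has $(w^h)^{y^*}_e\le\epsilon_H$. Therefore, by \eqref{eq:star},
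\[
\val_a(N_1)\le\val_{y^*}(N_1)\le f(y^*)+2k\sum_H\epsilon_H\le f(a)+3g+72g .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}
We run Algorithm~\ref{alg:step}.

\begin{algorithm}[ht]
\small
\begin{enumerate}
\item Classify the edges by Theorem~\ref{thm:classify}.
\item Lower the weight of each covered edge by $2Lu$. Add each virtual edge independently with probability $1/\tau$. Perturb priced edges with tolerance $\beta_e/L^3$, and all other edges with tolerance $u$. Call the resulting weights $\tw$.
\item Apply Lemma~\ref{lem:lazy}(ii) with floor $\dn R$ and horizon $R$. Let $y'$ be the result.
\item With $\theta=L^{-2}$, let $y''$ be $(1-\theta)y'+\theta\,(\dn r)$, rounded up. Apply Lemma~\ref{lem:recluster} to $y''$ and output $\hat y$.
\end{enumerate}
\caption{A descent step, for $R>r$}\label{alg:step}
\end{algorithm}

\paragraph{The value.}
Since $\tw\le w^h$, Lemma~\ref{lem:lazy} gives $f_{\tw}(y')\le f_{w^h}(\dn R)+2g$. On real edges $\tw\ge w-\theta\beta-3Lu$, so $f_{w-\theta\beta}(y')\le f_{w^h}(\dn R)+4g$. Now $w\le(1-\theta)(w-\theta\beta)+\theta(w+\beta)$. By convexity and Theorem~\ref{thm:classify}(b),
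\[
f(y'')\le(1-\theta)\big(f_{w^h}(\dn R)+4g\big)+\theta\big(f(y)+2\Gamma\big)+n .
\]
We have $f(y)\le f_{w^h}(\dn R)+\Gamma$ and $\theta\Gamma=g$. Hence $f(y'')\le f_{w^h}(\dn R)+8g$. Note that $y''\ge\dn R$. Lemmas~\ref{lem:recluster} and \ref{lem:hub} now give the required bound on $f(\hat y)$.

\paragraph{The time for Step 3.}
Only internal edges can have $\tw^{\dn R}_e>2R$, so the solver applies. Recall that $R/u=\tO(D)$. Inspecting the plain edges costs $\tO(D(n^2/\sqrt D+n\tau))$. Inspecting the priced edges costs $\tO(Rn^2/r)$. There are $\tO(n^2/\tau)$ sampled virtual edges, and they cost $\tO(n^2)$. Each of these bounds is $\tO(n^2\sqrt D)$.

Covered edges are too many to inspect, so we find the active ones differently. Call a virtual edge $(i,j)$, sampled or not, {\em low} for a dual $\pi$ if $\cov_\pi(i,j)<y_i+y_j-Lu$. A covered edge has $\tw_{ij}\le y_i+y_j-2Lu$. If its slack is at most $2u$, then a parallel virtual edge is low. So it suffices to list the low edges at each multiple of $u$.

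If a fixed dual has more than $2nL\tau$ low edges, then the sample misses all of them with probability at most $e^{-2nL}$. The duals of the solver are feasible, so no sampled edge is low for them. By a union bound over all duals, they have at most $2nL\tau$ low edges.

To list these edges, process the blossom forest bottom up, with $V$ as an extra root. For each current vertex set and each side of each hub, keep the vertices in a search tree ordered by $p_i-y_i$. When two sets are united at a node $K$, all pairs between them have the same $z$-term $\sum_{K'\supseteq K}z_{K'}$. For each vertex of the smaller set and each of its hubs, a range query in the larger set reports the low edges. We then insert the smaller set into the larger. This takes time $\tO(n)$ plus the size of the output. Over the whole run the cost is $\tO(n\tau R/u)=\tO(n^2\sqrt D)$.

\paragraph{The time for Step 4.}
At most $2n\tau$ edges lie inside a cluster of $y$ or inside a cluster of $y'$ (taken for $\tw$). They contribute $\tO(n\tau R/u)$ to the sum in Lemma~\ref{lem:recluster}. Any other edge has $w^{y'}_e\le\theta\beta_e+3Lu$ and $w^{\dn r}_e\le2r$. So it has $w^{y''}_e=\tO(r)$ and contributes $\tO(\sqrt D)$. This proves Theorem~\ref{thm:step}. \qed

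\section{Proof of Theorem~\ref{thm:classify}}\label{sec:classify}
\paragraph{An Overview.}
Let $U$ be the set of external edges that are not yet classified. As long as
\begin{equation}\label{eq:big}
|U|>n^2L^{12}/\sqrt D+n\tau L^5,
\end{equation}
we run one round of Algorithm~\ref{alg:round}. We show that each round prices or covers at least $|U|/16$ edges, so there are at most $L$ rounds. The remaining edges and the internal edges are declared plain, which gives (a). We need one outside result.

\begin{theorem}[Saranurak and Wang \cite{SW}]\label{thm:exp}
Given $\phi\in(0,1)$ and a graph with $m$ edges, loops allowed, in $\tO(m/\phi)$ time we can partition the vertices so that, with high probability, each part induces a graph of conductance at least $\phi$, and $O(\phi m\log^3m)$ edges join different parts.
\end{theorem}

In a round, let
\[
d=\frac{|U|}{64n},\qquad s=nL^4,\qquad \eta=\text{the largest power of two not exceeding }\frac{rd}{nL^7}.
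\]
By \eqref{eq:big} we have $d\ge2\tau$ and $32L^4u\le\eta\le r/L^7$.

\begin{algorithm}[ht]
\small
\begin{enumerate}
\item If at least half of the edges of $U$ have $w^y_e<-\eta$, price them and end the round.
\item Greedily split $V$ into $V^+,V^-$ so that the set $U'$ of crossing edges $e\in U$ with $w^y_e\ge-\eta$ has $|U'|\ge|U|/4$. Put each edge of $U'$ into $S$ independently with probability $\rho=s/|U'|$. Set $F=\emptyset$, and $q_e=1$ for all external edges. Perturb the internal edges with tolerance $u$, once for the whole round.
\item Repeat the following {\bf phase} $\sqrt D$ times.
\begin{enumerate}[(a)]
\item Put each external edge into $E_0$ independently with probability $\min\{1,\,2nL\sqrt D\,q_e/\sum_{e'}q_{e'}\}$.
\item Take the internal edges and $E_0\cup(S\setminus F)$. Raise the weights on $S\setminus F$ by $\eta$. Perturb the external edges afresh with tolerance $u$. Get $(M,\pi)$ from Lemma~\ref{lem:lazy}(i), with floor $\dn r$ and horizon $2r$.
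\item If $\obj(\pi)\ge f(y)+\Gamma$, add $M\cap(S\setminus F)$ to $F$ and return to (b).
\item Otherwise $\pi$ is the dual of this phase. Double $q_e$ for all external $e$ with $\cov_\pi(e)<w_e-Lu$.
\end{enumerate}
\item If $|F|<s/2$, price the edges of $U'$ that have $\cov_\pi(e)\ge w_e+\eta/2$ for the duals of at least a quarter of the phases.
\item Otherwise, add $L^4$ loops at each vertex of $(V,F)$ and apply Theorem~\ref{thm:exp} with $\phi=c/\log^3n$, for a small constant $c$. For each part $P$, let $H^\pm$ consist of the vertices of $P\cap V^\pm$ that have at least $d$ neighbours in $P$ along edges of $U'$. If both sets are nonempty, they form a hub, and the edges of $U'$ between them are covered.
\end{enumerate}
\caption{One round of the classification}\label{alg:round}
\end{algorithm}

We use the following property of $S$. Consider the subsets of $U'$ of two kinds: $\{e:\cov_\pi(e)\ge w_e+\eta/2\}$ for some dual $\pi$, and the set of edges inside the parts of some partition of $V$. There are at most $2^{nL+1}$ such subsets $Q$, and $U'$ is one of them. By the Chernoff bound and a union bound, all of them satisfy
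\begin{equation}\label{eq:sample}
\big|\,|Q\cap S|-\rho|Q|\,\big|\le s/100 .
\end{equation}
In particular $0.99s\le|S|\le2s$.

\begin{lemma}\label{lem:time}
A round takes $\tO(n^2\sqrt D)$ time.
\end{lemma}
\begin{proof}
In Step 3(b) an external edge $(i,j)$ has weight at most $y_i+y_j+\eta$, which exceeds the floor at its ends by at most $4r$. So the preprocessing involves only internal edges, and is done once per round. Each call has $\tO(n\tau+n\sqrt D)=\tO(nD)$ edges. It takes $\tO(n^2+nD\cdot r/u)=\tO(n^2)$ time.

Suppose that Step 3(c) adds $\kappa$ edges of $M$ to $F$. Then
\begin{equation}\label{eq:success}
\val_{\dn r}(M)+\eta\kappa\ge\obj(\pi)\ge f(y)+\Gamma ,
\end{equation}
where $\val$ uses the true weights $w$. Hence $\kappa\ge\Gamma/\eta$. This happens at most $|S|\eta/\Gamma\le\sqrt D$ times, so there are at most $2\sqrt D$ calls. The other work is $\tO(n^2)$ per phase.
\end{proof}

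\begin{lemma}\label{lem:price}
Suppose that the round prices a set $Q$ of edges. Let $\beta'=\eta/16$ on $Q$ and $\beta'=0$ elsewhere. Then $|Q|\ge|U|/16$ and $f_{w+\beta'}(\dn r)\le f(y)+2\Gamma$.
\end{lemma}
\begin{proof}
If the round ends in Step 1, then $f_{w+\beta'}(\dn r)\le f_{w+\beta'}(y)=f(y)$. So consider Step 4.

Say that a dual {\em violates} $e$ if $\cov_\pi(e)<w_e-Lu$. Fix a phase. If a fixed dual violates more than a $1/\sqrt D$ fraction of the total $q$-weight, then $E_0$ misses all its violated edges with probability at most $e^{-2nL}$. The dual of the phase violates no edge of $E_0$. By a union bound over all duals, the phase multiplies $\sum_eq_e$ by at most $1+1/\sqrt D$. Thus $\sum_eq_e\le3n^2$ at the end, and each external edge is violated in at most $L/2$ phases.

Since $p\ge\dn r$, an external edge always has $\cov_\pi(e)\ge w_e-2r$. Internal edges are never violated. Hence, for every edge, the average of $(w_e-\cov_\pi(e))^+$ over the phases is at most $Lu+Lr/\sqrt D=2Lu$.

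The final set $S\setminus F$ has at least $0.49s$ edges. In every phase they satisfy $\cov_\pi(e)\ge w_e+\eta-Lu\ge w_e+\eta/2$. By \eqref{eq:sample}, in every phase at least $0.48|U'|$ edges of $U'$ satisfy $\cov_\pi(e)\ge w_e+\eta/2$. By averaging, $|Q|\ge0.3|U'|\ge|U|/16$.

On $Q$ the average of $\cov_\pi(e)$ is at least $w_e+\eta/8-2Lu\ge w_e+\eta/16$. So on every edge it is at least $w_e+\beta'_e-2Lu$. The dual of each phase has $\obj(\pi)<f(y)+\Gamma$. Averaging \eqref{eq:weak} over the phases gives $f_{w+\beta'}(\dn r)\le f(y)+\Gamma+nLu$.
\end{proof}

We turn to Step 5. The matchings that produced $F$ were computed with the short horizon $2r$. Nevertheless their edges are close to tight for $y^*$.

\begin{lemma}\label{lem:tight}
$\sum_{e\in F}(-w^{y^*}_e)^+\le\xi|F|$, where $\xi=\eta R/r$.
\end{lemma}
\begin{proof}
Let $M$ be a matching that added $\kappa$ edges to $F$. The function
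\[
\psi(t)=f(y)-\val_{\dn t}(M)=\big[f(y)-\val_y(M)\big]+\sum_{i\in\free(M)}\min\{y_i,t\}
\]
is concave, and $\psi(0)\ge0$. By \eqref{eq:success}, $\psi(R)\le(R/r)\psi(r)\le(R/r)(\eta\kappa-\Gamma)$. By \eqref{eq:star},
\[
f(y^*)-\val_{y^*}(M)\le3g+\psi(R)\le\xi\kappa .
\]
The left side is at least $\sum_{e\in M}(-w^{y^*}_e)^+$, because deleting the edges with $w^{y^*}_e<0$ from $M$ raises $\val_{y^*}$ by this amount. Now sum over the matchings $M$.
\end{proof}

\begin{lemma}\label{lem:cover}
If the round ends in Step 5, then it covers at least $|U|/16$ edges. Its hubs satisfy the inequality in Theorem~\ref{thm:classify}(c), for numbers $\epsilon_H$ whose sum is at most $18R/L^3$.
\end{lemma}
\begin{proof}
For small $c$, at most $s/10$ edges of $F$ join different parts. So at least $0.4s$ edges of $S$ lie inside parts, and by \eqref{eq:sample} so do at least $0.39|U'|$ edges of $U'$. At most $nd\le|U'|/16$ of these have an end with fewer than $d$ neighbours in its part. The rest, more than $|U'|/4$ edges, are covered.

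Define $\ell_i=y^*_i-y_i$ on $V^+$ and $\ell_j=y_j-y^*_j$ on $V^-$. For $e=(i,j)\in U'$ with $i\in V^+$ we have $\ell_i-\ell_j=w^y_e-w^{y^*}_e$. Call $e$ {\em regular} if its ends lie in different clusters of $y^*$. A regular edge has $w^{y^*}_e\le0$ and $-\eta\le w^y_e\le0$, so
\begin{equation}\label{eq:regular}
-\eta\le\ell_i-\ell_j\le(-w^{y^*}_e)^+ .
\end{equation}
By Lemma~\ref{lem:tight}, the sum of $|\ell_i-\ell_j|$ over the regular edges of $F$ is at most $(\eta+\xi)|F|\le4\xi s$.

Each vertex meets at most $\tau$ irregular edges of $U'$. These are determined before $S$ is drawn, and $\rho\le1/\tau$ by \eqref{eq:big}. So with high probability each vertex meets at most $L$ irregular edges of $S$. Let $P$ be a part and let $Z\subset P$ with $|Z|\le|P|/2$. Because of the loops, at least $\phi L^4|Z|\ge2L|Z|$ edges of $F$ join $Z$ to $P\setminus Z$. At least $|Z|$ of them are regular.

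Let $\alpha$ be a median of $\ell$ on $P$, and let $\dev(P)=\sum_{i\in P}|\ell_i-\alpha|$. Apply the last bound to $Z=\{i\in P:\ell_i>t\}$ for $t>\alpha$, and to $Z=\{i\in P:\ell_i<t\}$ for $t<\alpha$. Integrating over $t$ shows that $\dev(P)$ is at most the sum of $|\ell_i-\ell_j|$ over the regular edges of $F$ inside $P$. Hence $\sum_P\dev(P)\le4\xi s$.

Now let $H$ be the hub of $P$. A vertex $i\in H^+$ is joined by regular edges of $U'$ to at least $d-\tau\ge d/2$ distinct vertices of $P$. Averaging the left inequality of \eqref{eq:regular} over them gives $\ell_i\ge\alpha-\eta-2\dev(P)/d$. In the same way, $\ell_j\le\alpha+\eta+2\dev(P)/d$ for $j\in H^-$. So for {\em all} such pairs, adjacent or not,
\[
(y^*_i+y^*_j)-(y_i+y_j)=\ell_i-\ell_j\ge-\epsilon_H,\qquad\text{where }\epsilon_H=2\eta+4\dev(P)/d .
\]
A part that contains a hub has at least $d$ vertices, so there are at most $n/d$ hubs. Therefore
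\[
\sum_H\epsilon_H\le\frac{2\eta n+16\xi s}d\le\frac{18\xi s}d=\frac{18R\,nL^4}{r}\cdot\frac\eta d\le\frac{18R}{L^3}.\qedhere
\]
\end{proof}

We can now conclude Theorem~\ref{thm:classify}. The hubs of one round are vertex disjoint and there are at most $L$ rounds, so Lemma~\ref{lem:cover} gives (c).

For (b), let $\beta$ be $1/L$ times the sum of the vectors $\beta'$ of Lemma~\ref{lem:price}. This is a convex combination of these vectors and the zero vector, so $f_{w+\beta}(\dn r)\le f(y)+2\Gamma$. An edge priced in a round with parameter $\eta$ has $\beta_e=\eta/(16L)\in[L^3u,r]$. That round contributes at most $16L|U|/\eta=\tO(n^2/r)$ to $\sum_e1/\beta_e$. The running time follows from Lemma~\ref{lem:time}. \qed

\section{Proof of Theorem~\ref{thm:core}}\label{sec:scale}
Pad $G$ so that $n$ is a power of two and at least $n/2$ vertices are isolated. The padding vertices are a reserve of {\em dummies}. Round $D$ to a power of four in $[2L,n^{2/3}]$; this affects the bounds only by logarithmic factors.

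Put $t_0=DL^3$. Multiply the weights by $2nLt_0$ and perturb all edges with tolerance $t_0$. The perturbation changes the weight of a matching by at most $nLt_0/2$. So in any subgraph, an optimum matching for the new weights is also optimum for the input weights. From now on $w$ denotes the new weights and $W^*$ their maximum.

\paragraph{The scales.}
We maintain a simple graph containing $G$, a power of two $\Gamma$, and an integer $\tau$-clustered potential $y$ with $f(y)\le\nu+\Gamma$. Here $f$ and $\nu$ refer to the current graph. Whenever $y$ changes, we lower each $y_i$ to at most the largest positive weight at $i$, or to $0$ if there is none. This keeps the clusters and does not raise $f(y)$. Initially all $y_i=W^*$ before this lowering, and $\Gamma$ is the least power of two with $\Gamma\ge nW^*$.

While $\Gamma>nL^3$ we perform the following scale, with the parameters \eqref{eq:param}. Apply Theorem~\ref{thm:step} for each $R=2Lu,4Lu,\dots,\Rm$. If some output has $f(\hat y)\le f(y)-g$, replace $y$ by $\hat y$ and start over. This happens at most $\Gamma/g=L^2$ times.

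When no output is this good, Theorem~\ref{thm:step} shows that for each of these $R$,
\[
f(y)-f(\dn R)\le f(y)-f(\dn{\tfrac R2})+O(g).
\]
Also $f(y)-f(\dn{Lu})\le nLu=g$. There are at most $L$ values of $R$, so
\[
f(y)-f(\dn\Rm)=O(Lg)\le\Gamma/2 .
\]
Let $M$ attain $f(\dn\Rm)$; we do not compute it. Since $\val_y(M)\le f(y)$, it has at most $\Gamma/\Rm=n/D$ free vertices with $y_i>\Rm$.

Take $n/D$ unused dummies, which have potential $0$. Join each of them to every input vertex and every previously used dummy $i$, by an edge of weight $y_i$. The new edges have $w^y_e=0$, so $f(y)$ and the clusters are unchanged. Matching the free vertices of $M$ with $y_i>\Rm$ to the new dummies shows that now $\nu\ge\val_{\dn\Rm}(M)\ge f(y)-\Gamma/2$. We halve $\Gamma$, and the scale ends.

There are at most $L$ scales. They use at most $Ln/D\le n/2$ dummies and take $\tO(n^2\sqrt D)$ time. No weight ever exceeds $W^*$.

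\paragraph{Extracting a matching.}
At the end $\Gamma=nL^3$, $u=1$ and $\Rm=t_0$. Perturb the edges at dummies with tolerance $1$, and call the resulting weights $\tw$. The edges of $G$ keep their initial perturbation, for which the conclusion of Lemma~\ref{lem:perturb} holds. Apply Lemma~\ref{lem:lazy}(i) with floor $a=\dn\Rm$ and horizon $\Rm$. Each edge of $G$ is inspected $O(1)$ times, and each of the $\tO(n^2/D)$ other edges is inspected $\tO(D)$ times. So we obtain a state $(M,\pi)$ in $\tO(n^2+n\tau^2)$ time.

Suppose that $M$ has $h$ free vertices with $a_i>0$. Then
\[
f(y)\ge\val^{\tw}_a(M)+h\Rm\ge\nu-nLu+h\Rm ,
\]
and hence $h\le2n/D$. Let $X$ consist of the input vertices that are matched to dummies, or that are free and have $a_i>0$. Then $|X|\le(L+2)n/D$.

The edges of $M$ that belong to $G$ form a maximum weight matching of $G-X$. Indeed, replacing them by a heavier matching of $G-X$ would keep all free vertices with $a_i>0$ free, and so would increase $\val^{\tw}_a(M)$. This proves the first claim.

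\paragraph{Finishing exactly.}
Attach to each used dummy a new pendant vertex $i$, by an edge of weight $2W^*$, and set $p_i=2W^*$. We still have a state, and it has $\tO(n/D)$ free vertices with $p_i>0$. By (E2) and (E3), $\tO(n/D)$ searches of cost $\tO(n^2)$ each produce a maximum weight matching. That matching contains every pendant edge, since these are heavier than all other edges. Its remaining edges form a maximum weight matching of $G$. \qed

\section{Proof of Theorem~\ref{thm:approx}}\label{sec:approx}
The vertices of $X$ may carry much of the weight, so Theorem~\ref{thm:core} does not directly give a multiplicative guarantee. We show that the heavy edges leave a problem with half as many vertices.

Let $M$ be a maximum weight matching of $G-X$, where $|X|\le h$. Fix $x>0$. Call an edge {\em heavy} if $w_e>x$ and {\em light} otherwise. Let $M_\ell$ be the set of light edges of $M$. Let $\lambda_i$ be the weight of the edge of $M_\ell$ at $i$, or $0$ if there is none. Give each heavy edge the weight $w'_{ij}=w_{ij}-\lambda_i-\lambda_j$, and let $\nu'$ be the maximum of $w'$ over matchings of heavy edges.

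Any such matching $N$, together with the edges of $M_\ell$ that it does not touch, is a matching of $G$ of weight at least $w'(N)+w(M_\ell)$. In particular $\nu'\le\nu$.

\begin{lemma}\label{lem:heavy}
$\nu'+w(M_\ell)\ge\nu-2hx$.
\end{lemma}
\begin{proof}
Let $M^*$ be optimum. From each vertex of $X$, follow its path in $M\triangle M^*$ to the first light edge, if there is one. Let $Q$ be the set of these edges, so $w(Q)\le hx$. Let $\Pi$ be the union of the components of $(M\triangle M^*)\setminus Q$ that meet $X$. All edges of $\Pi$ are heavy.

Put $N_1=(M\setminus Q)\triangle\Pi$ and $N_2=(M^*\setminus Q)\triangle\Pi$. These are matchings, and $w(N_1)+w(N_2)=w(M)+\nu-w(Q)$. The matching $N_2$ avoids $X$, so $w(N_2)\le w(M)$ and $w(N_1)\ge\nu-hx$.

The light edges of $N_1$ are exactly $M_\ell\setminus Q$. Let $N$ be the set of its heavy edges. Then $N$ touches $M_\ell$ only in $Q$, so
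\[
w'(N)+w(M_\ell)\ge w(N)+w(M_\ell)-2w(M_\ell\cap Q)=w(N_1)-w(M_\ell\cap Q)\ge\nu-2hx .\qedhere
\]
\end{proof}

The next lemma is a standard exchange argument.

\begin{lemma}\label{lem:kernel}
Let $A$ be a vertex cover of a weighted graph, and let $I$ be the set of the other vertices. Let $Q$ be a maximum weight matching among the edges between $A$ and $I$. Then some maximum weight matching of the graph uses only $A$ and the vertices matched by $Q$.
\end{lemma}
\begin{proof}
Choose an optimum matching $N$ whose set $N_I$ of edges at $I$ minimizes $|N_I\triangle Q|$. Suppose that $N$ matches a vertex of $I$ that is free in $Q$. Let $P$ be the path of $N_I\triangle Q$ that starts there. Every vertex of $A$ on $P$ is matched by an edge of $N_I$, so both $N\triangle P$ and $Q\triangle P$ are matchings. Since $Q\triangle P$ is no heavier than $Q$, the matching $N\triangle P$ is no lighter than $N$. This contradicts the choice of $N$.
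\end{proof}

Let $n_0$ be the initial number of vertices and put $\delta'=\delta/\log_2n_0$. The algorithm is recursive. On a graph with $n\le n_0^{2/3}$ vertices it runs Edmonds' algorithm. Otherwise it chooses $D=\tO(1/\delta')$ so large that the bound $h=\tO(n/D)$ on $|X|$ in Theorem~\ref{thm:core} is at most $\delta'n/32$. If $D>n^{2/3}$, it solves the problem exactly, in $\tO(n^{7/3})\le\tO(n^2\sqrt D)$ time.

In the remaining case we compute $X$ and $M$. The greedy algorithm gives a value $\mu$ with $\nu/2\le\mu\le\nu$. If $\mu=0$ we are done; otherwise set $x=\delta'\mu/(2h)$. A matching of heavy edges has at most $\nu/x\le4h/\delta'\le n/8$ edges. So a maximal one yields a vertex cover $A$ of the heavy edges with $|A|\le n/4$.

Discard the heavy edges with $w'_e\le0$, and apply Lemma~\ref{lem:kernel} to the rest with the weights $w'$. The bipartite matching $Q$ is found in $\tO(n^2)$ time by the minimum cost flow algorithm of \cite{BLL}. We are left with an instance that has optimum $\nu'$ and at most $n/2$ vertices. We solve it recursively, and add the edges of $M_\ell$ that the solution does not touch.

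By Lemma~\ref{lem:heavy}, a level of the recursion loses at most $2hx\le\delta'\nu$. The optimum does not increase from one level to the next, and there are at most $\log_2n_0$ levels. So the total loss is at most $\delta$ times the optimum. Each level takes $\tO(n_0^2/\sqrt\delta)$ time. This proves Theorem~\ref{thm:approx}. \qed

\end{document}
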